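\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\fL}{\mathfrak L}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\re}{Re}

\title{Core--cocore Koszul duality for conical symplectic resolutions}
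\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that wrapped Floer cohomology in any conical symplectic resolution is finitely generated in each degree. We deduce that, over any field, the microlocal skyscraper sheaves on the core are Koszul dual to the simple perverse microsheaves. For stably polarized resolutions, such as quiver varieties and Slodowy varieties, we also show that (1) symplectic cohomology is the Hochschild cohomology of the endomorphism dga of the simple objects, and (2) the simple objects are rigid and have linearly independent characteristic cycles. The proofs rest on analogues of the theorems of Myers and Synge for plurisubharmonic Hamiltonians.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about the size of wrapped objects on symplectic resolutions. We first describe three places where the question arises.

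\subsection{Motivation: Microsheaves}
Let $X$ be a conical symplectic resolution of complex dimension $2n$. The real part of the holomorphic symplectic form makes $X$ a Liouville manifold, whose core is the central fibre $C$. Let $C_1,\dots,C_r$ be the $n$-dimensional components of $C$. The category $\msh_C(X)$ of microsheaves on $C$ is generated by the microlocal skyscraper sheaves $P_1,\dots,P_r$, which corepresent the microstalks along these components \cite{Nad,NS}.

For a cotangent bundle $T^*M$, the endomorphism dga of the skyscraper is the algebra of chains on the based loop space of $M$. Thus $H^0\End(\bigoplus P_i)$ is a microlocal version of the group algebra of a fundamental group. The definition gives no bound on its size.

Kuwagaki and Saito \cite{KS} constructed the $P_i$ explicitly for the resolution of the $A_n$ surface singularity, in order to put Hodge structures on them. They asked whether wrapped objects can be approximated by complex constructible objects of finite rank, and how their endomorphisms are related to a bar construction \cite[\S5.2, \S6.2]{KS}. A basic question behind both is whether $\End(\bigoplus P_i)$ has finite-dimensional cohomology in each degree.

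\subsection{Motivation: Fukaya category}
Under the comparison of Ganatra--Pardon--Shende \cite{GPS3}, the $P_i$ correspond to cocores. Following Etg\"u--Lekili and Ekholm--Lekili \cite{EtL,EkL}, one hopes that the cocores are Koszul dual to the core. This is stated in \cite[\S7.4]{KS} as a conjecture which fails in general but holds in many examples.

Among symplectic resolutions, the cases known to us are cotangent bundles, ADE surfaces \cite{EtL,LU}, and hypertoric varieties \cite{CGH}. The proofs use the topology of loop spaces or an explicit presentation of the category. For other classes of Weinstein manifolds, see \cite{EkL,Li,LU}. No such presentation is known for a general symplectic resolution. Its core can have singular components, and it need not carry a Hamiltonian torus action.

\subsection{Motivation: Geometric representation theory}
By the microlocal Riemann--Hilbert correspondence \cite{CKNS2}, complex perverse microsheaves of finite rank on $C$ are Betti counterparts of finite-dimensional representations of a quantization of $X$. A quantization has finitely many finite-dimensional irreducible representations \cite{ES}. By a result of Baranovsky and Ginzburg recorded in \cite{BL}, their characteristic cycles are linearly independent when localization holds.

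These results do not control objects of infinite rank, just as the finite-dimensional representations of a group do not decide whether it is finite. Nor do they apply to coefficients of positive characteristic. We prove statements that cover both.

\subsection{Summary}
In \S\ref{sec:csr}, we recall the geometry of $X$ and choose a plurisubharmonic Hamiltonian for wrapping. In \S\ref{sec:index} and \S\ref{sec:myers}, we show that the Maslov index grows linearly along every trajectory of its flow. This gives our first theorem.

\begin{theorem}\label{thm:A}
Let $X$ be any conical symplectic resolution, and let $L,L'$ be exact graded Lagrangian branes which are cylindrical at infinity. Then $HW^j(L,L';\bZ)$ is finitely generated for every $j$, and vanishes for $j\gg0$.
\end{theorem}

This is an analogue of Myers' theorem on the finiteness of the fundamental group. In \S\ref{sec:synge}, we prove an analogue of Synge's theorem on simple connectivity.

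\begin{theorem}\label{thm:B}
For any conical symplectic resolution $X$, the canonical map $H^{2n}(X)\to SH^{2n}(X)$ is surjective, and $SH^j(X)=0$ for $j>2n$. This holds over any commutative ring.
\end{theorem}

In \S\ref{sec:koszul}, we turn to Koszul duality. The following is the main result.

\begin{theorem}\label{thm:C}
Let $X$ be any conical symplectic resolution and $k$ any field. Put $P=\bigoplus_iP_i$ and $A=\End(P)$.
\begin{enumerate}
\item We have $H^j(A)=0$ for $j>0$, and $\dim H^j(A)<\infty$ for all $j$. The perverse microsheaves on $C$, of arbitrary rank, are the modules over the finite-dimensional algebra $H^0(A)$.
\item Let $S$ be the direct sum of the finitely many simple perverse microsheaves on $C$. Put $E=\End(S)$ and $M=\Hom(P,S)$. Then $A$ and $E$ are Koszul dual, that is, the natural maps
\[
E\longrightarrow\End_A(M),\qquad A^{\op}\longrightarrow\End_E(M)
\]
are quasi-isomorphisms.
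\item Every compact object of $\msh_C(X)$ is the limit of a tower of microsheaves of finite rank on $C$.
\end{enumerate}
\end{theorem}

In particular, $A^\op$ is computed by the bar construction of $E$ with coefficients in $M$.

The comparison theorem of \cite{GPS3} requires a stable polarization. One exists for Nakajima quiver varieties, hypertoric varieties and Slodowy varieties of every type (Example~\ref{ex:pol}). In that case $A^\op$ is the endomorphism algebra of the cocores $D_1,\dots,D_r$ in the wrapped Fukaya category $\cW(X)$, and we obtain more.

\begin{theorem}\label{thm:D}
Suppose that $X$ is stably polarized and $k$ is algebraically closed.
\begin{enumerate}
\item We have $SH^*(X;k)\cong HH^*(E)$.
\item Every simple perverse microsheaf $S_a$ on $C$ satisfies $\Ext^1(S_a,S_a)=0$. The characteristic cycles of the $S_a$ are linearly independent in $H_{2n}(C;k)$, and their number is $\dim SH^{2n}(X;k)$.
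\item Suppose that each $C_i$ is smooth and admits a brane structure. (The latter is automatic in characteristic $2$.) Then $\End(\bigoplus C_i)$ and $\End(\bigoplus D_i)$ are Koszul dual over $k^r$. Every closed exact Lagrangian brane is an iterated cone of shifts of the $C_i$.
\end{enumerate}
\end{theorem}

Part (3) is the core--cocore conjecture as formulated in \cite{KS}, for the fully wrapped category. Theorem~\ref{thm:C}(2) is its extension to singular cores. The Appendix proves Theorem~\ref{thm:C} in the absence of a polarization. We do not prove that $E$ is formal, and we do not construct Hodge structures or an Adams grading.

Let us outline the index estimate. In a suitable complex symplectic frame along a trajectory, the linearized flow is generated by the Levi form of the Hamiltonian alone. It is therefore a nonnegative path of symplectic matrices. Homogeneity under $\bC^*$ forces strictly positive rotation along any trajectory that stays over a compact part of one symplectic leaf of the singular variety. Every compact invariant set contains such a trajectory, and this is enough for a uniform bound.

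Several classical ideas enter. We use multiplication by $\sqrt{-1}$ to reflect a spectrum, as in the proof of the Andreotti--Frankel theorem \cite{AF}. The index count is of the kind used for convex Hamiltonian systems \cite{Eke}. Our test fields were suggested by Tsukamoto's argument for K\"ahler manifolds of positive holomorphic sectional curvature \cite{Tsu}.

\subsection*{Notation}
\begin{itemize}
\item Tangent vectors are real, $I$ is the complex structure, and $\omega(Iu,v)=\sqrt{-1}\,\omega(u,v)$. We put $\sigma=\re\omega$, so that $\sigma(Iu,v)=\sigma(u,Iv)$.
\item For a real covector $\xi$, we define $\xi^\sharp$ by $\sigma(\xi^\sharp,-)=-\xi$. The Hamiltonian vector field of $K$ is $(dK)^\sharp$.
\item Floer groups are graded cohomologically. A critical point of a $C^2$-small Hamiltonian has degree equal to its Morse index. Theorems~\ref{thm:A} and~\ref{thm:B} hold for any background class in $H^2(X;\bZ/2)$. The Maslov data for microsheaves are specified in \S\ref{sec:prelim}.
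\item $\Hom$, $\End$, limits and colimits are derived.
\end{itemize}

\section{Conical symplectic resolutions}\label{sec:csr}
\subsection{Preliminaries}
A \emph{conical symplectic resolution} is a smooth connected complex variety $X$ of dimension $2n>0$, with an algebraic symplectic form $\omega$ and a $\bC^*$-action, such that:
\begin{enumerate}
\item $t^*\omega=t^d\omega$ for some $d\ge1$;
\item $\pi\colon X\to X^\aff=\operatorname{Spec}\bC[X]$ is projective and birational;
\item the action contracts $X^\aff$ to a point $o$ as $t\to0$.
\end{enumerate}
We put $C=\pi^{-1}(o)$. The inclusion $C\subset X$ is a homotopy equivalence. We use the following two results.

\begin{theorem}[Kaledin {\cite[\S2]{Kal1}}]\label{thm:leaves}
The Poisson variety $X^\aff$ is a finite disjoint union of symplectic leaves, which are smooth locally closed subvarieties. The boundary of a leaf is a union of leaves of smaller dimension. The fibre $C$ is isotropic, and $H^1(C;\bZ)=0$.
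\end{theorem}

The action rescales the Poisson bracket, so it permutes the leaves. Since there are finitely many, each leaf is $\bC^*$-stable, and its symplectic form has weight $d$.

\begin{theorem}[Kaledin, Namikawa; see \cite{Kal2}, {\cite[\S2]{BPW}}, {\cite[\S2.2]{BLPW}}]\label{thm:twistor}
Let $\eta\in H^2(X;\bZ)$ be an ample class. There is a smooth family $\mathcal X\to\bC$ of symplectic varieties $(X_\zeta,\omega_\zeta)$ with central fibre $(X,\omega)$, such that $[\omega_\zeta]=\zeta\eta$ and $X_\zeta$ is affine for $\zeta\ne0$. Regular functions on $X$ extend to $\mathcal X$.
\end{theorem}

\subsection{A plurisubharmonic Hamiltonian}
The \emph{Levi form} of a real function $K$ is given in holomorphic coordinates by
\[
h_K(u,v)=\tfrac12\bigl(\Hess K(u,v)+\Hess K(Iu,Iv)\bigr).
\]
It is an $I$-invariant real symmetric form, and is natural under holomorphic maps.

\begin{lemma}\label{lem:euler}
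If $Z$ is a holomorphic vector field and $(IZ)K=0$, then $2h_K(Z,-)=d(ZK)$.
\end{lemma}
\begin{proof}
In holomorphic coordinates, the derivative $DZ$ is complex linear. Differentiating $ZK$ along $v$, and $(IZ)K$ along $Iv$, gives
\[
\Hess K(Z,v)+dK(DZ\,v)=d(ZK)(v),\qquad \Hess K(IZ,Iv)-dK(DZ\,v)=0.
\]
Add the two equations.
\end{proof}

Embed $X^\aff$ in $\bC^e$ by homogeneous generators, so that $\bC^*$ acts on $\bC^e$ with positive weights. Define a smooth function $\rho>0$ on $\bC^e\setminus0$ by $|\rho(z)^{-1}\cdot z|=1$. Then $\rho(t\cdot z)=|t|\rho(z)$.

\begin{lemma}\label{lem:psh}
On $\bC^e\setminus0$, the function $\log\rho$ is plurisubharmonic, and $\rho^d$ is strictly plurisubharmonic.
\end{lemma}
\begin{proof}
It suffices to work on the unit sphere $\{\rho=1\}$. By Lemma~\ref{lem:euler}, the complex line tangent to the $\bC^*$-orbit lies in the radical of $h_{\log\rho}$. A complement to this line is the complex tangent space of the sphere. There $h_{\log\rho}$ is positive definite, because the sphere is strictly pseudoconvex. Exponentiating adds a positive multiple of $|\partial\log\rho|^2$, which is positive on the remaining line.
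\end{proof}

Let $Z$ be $1/d$ times the generator of the action of $\bR_{>0}$. Then $\mathcal L_Z\sigma=\sigma$. On $X\setminus C$ we put
\[
H=\rho^d\circ\pi,\qquad V=(dH)^\sharp,\qquad \Sigma=\{H=1\},
\]
and we extend $H$ by zero on $C$. The function $H$ is proper, with $ZH=H$ and $(IZ)H=0$. So $\lambda=\sigma(Z,-)$ makes $X$ a Liouville manifold with core $C$, and $V$ is the Reeb field on $\Sigma$. Note that $[Z,V]=0$. The Levi form of $H$ is nonnegative, and its radical is $\ker d\pi$.

The field $Z$ is the gradient of a Morse--Bott function $\psi$, namely a multiple of the moment map for an $S^1$-invariant K\"ahler form. Hence $X$ is Weinstein up to deformation; see \cite[\S2]{NS2} and \cite{Ziv}.

\subsection{Cocores}
\begin{lemma}\label{lem:cocore}
For each $i$ there is an exact Lagrangian disk $D_i$, cylindrical at infinity, which meets $C$ only once, transversally, at a smooth point $x_i$ of $C$ lying on $C_i$.
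\end{lemma}
\begin{proof}
If $C_i$ is fixed pointwise, take the attracting cell of any such point $x_i$. It is an affine space with all weights equal to $d$, so the weight $d$ form $\omega$ vanishes on it. Near $x_i$ it meets $C$ only at $x_i$. By invariance the same holds globally.

Otherwise, take $x_i$ not fixed. Near $x_i$, the level set of $\psi$ is a contact hypersurface, meeting $C$ in a Legendrian. Each trajectory of $Z$ crosses it at most once, so its symplectization embeds in $X$. Take the linking disk of the Legendrian at $x_i$ \cite[\S5.3]{GPS2}.
\end{proof}

We call the $D_i$ the \emph{cocores}. Their Poincar\'e duals form a basis of $H^{2n}(X;\bZ)$, dual up to sign to the classes $[C_i]$.

\section{Plurisubharmonic Hamiltonians and the Maslov index}\label{sec:index}
\subsection{Index growth}
Consider a symplectic manifold of real dimension $2\nu$, with its bundle $\LGr$ of Lagrangian planes. A compatible almost complex structure and a trivialization of the square of its canonical bundle define a \emph{phase}
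\[
\alpha=\tfrac1{2\pi}\arg{\det}^2\colon\LGr\to\bR/\bZ.
\]
For a path in $\LGr$, let $\Delta\alpha$ be the change of a real lift of $\alpha$. For a Hamiltonian flow $\phi_t$, let $\Theta_t(\ell)$ be $\Delta\alpha$ of the path $(D\phi_s\ell)_{0\le s\le t}$. Then
\begin{equation}\label{eq:cocycle}
\Theta_{t+s}(\ell)=\Theta_t(\ell)+\Theta_s(D\phi_t\ell).
\end{equation}
If two paths $\ell,\ell'$ in $\LGr$ cover the same path in the manifold, their Maslov index \cite{RS} satisfies
\begin{equation}\label{eq:maslov}
|\mu(\ell,\ell')-\Delta\alpha(\ell)+\Delta\alpha(\ell')|\le\nu.
\end{equation}
In particular, $|\Theta_t(\ell)-\Theta_t(\ell')|\le\nu$ for two planes at the same point.

Our manifolds will have vanishing $H^1(-;\bZ)$. Any two phases then differ by a real function on $\LGr$. So, over a compact invariant set, $\Theta_t$ is independent of the phase up to a bounded error.

\begin{definition}
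Let $F$ be a function on a Liouville domain which has the boundary as a regular level set and increases outward. The domain has \emph{linear index growth} if there are $c,c'>0$ such that the flow of $F$ satisfies
\[
\Theta_t(\ell)\ge ct-c'
\]
for all $t\ge0$ and all Lagrangian planes $\ell$ at boundary points.
\end{definition}

This does not depend on $F$. Indeed, it can be tested on planes tangent to the boundary, and changing $F$ only reparametrizes the motion of such a plane.

\begin{lemma}\label{lem:finite}
If a Liouville domain has linear index growth, then $HW^j(L,L';\bZ)$ is finitely generated for all $j$ and zero for $j\gg0$, for any two exact cylindrical graded branes.
\end{lemma}
\begin{proof}
After a generic Hamiltonian perturbation of $L'$, all Reeb chords from $\partial L$ to $\partial L'$ are nondegenerate. The contact form is unchanged. There are then finitely many chords of bounded length.

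The wrapped complex of a Hamiltonian which is quadratic at infinity has finitely many interior generators, and one generator for each chord \cite{Abo}. Take a cylindrical phase, so that the gradings of $L$ and $L'$ are bounded. The degree of a chord of length $T$ is then $-\Theta_T+O(1)$, which is at most $-cT+O(1)$. So, for every $j$, only finitely many generators have degree at least $j$.
\end{proof}

\subsection{The linearized flow}
Now let $\sigma$ be the real part of a holomorphic symplectic form in complex dimension $2n$, so that $\nu=2n$. A reduction of the structure group from $Sp(2n,\bC)$ to the compact group $Sp(n)\subset SU(2n)$ gives the \emph{canonical phase}. It is constant on complex Lagrangian planes, since $Sp(n)$ acts transitively on them.

Let $K$ be a real function with Levi form $h$. Define an endomorphism $B$ of the tangent bundle by
\[
Bu=h(u,-)^\sharp.
\]
Since $h$ is $I$-invariant, $BI=-IB$. For a vector field $u$ along a trajectory of $K$, let $\mathcal Lu$ be its derivative with respect to the linearized flow. Put
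\[
\nabla u=\mathcal Lu+Bu.
\]
Thus the linearized flow is given by the equation $\nabla u=Bu$.

\begin{lemma}\label{lem:connection}
The connection $\nabla$ is complex linear and preserves $\omega$. This also holds for time-dependent $K$.
\end{lemma}
\begin{proof}
In holomorphic Darboux coordinates, write $\Hess K=h+q$. Then $q(Iu,v)=q(u,Iv)$. So $Qu=q(u,-)^\sharp$ is complex linear. It preserves $\sigma$ infinitesimally, and hence also $\omega$. The linearized flow is $\dot u=(Q+B)u$, so $\nabla=d/dt-Q$.
\end{proof}

\subsection{An index form}
Suppose that $h\ge0$, and let $\gamma\colon[0,T]\to X$ be a trajectory. For a smooth vector field $a$ along $\gamma$, let $u_a$ be the solution of
\[
\nabla u_a=Ba,\qquad u_a(0)=0.
\]
Define a quadratic form
\[
\cI_\gamma(a)=\int_0^T\bigl(h(a,a)-h(u_a,u_a)\bigr)\,dt.
\]
We use $a$ as the variable because $B$ need not be invertible.

\begin{proposition}\label{prop:index}
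Suppose that $\cI_\gamma$ is negative definite on a real vector space of dimension $l\ge0$. Then $\Theta_T(\ell)\ge l/2-5n$ for every Lagrangian plane $\ell$ at $\gamma(0)$.
\end{proposition}
\begin{proof}
Trivialize $\gamma^*TX$ by $\nabla$-parallel transport. By Lemma~\ref{lem:connection}, both $I$ and $\omega$ become constant, and the linearized flow becomes $\dot u=B_tu$. Fix a constant complex Lagrangian subspace $\Lambda$. Its phase is constant along $\gamma$.

We may assume that $h_t$ is positive definite. To see this, add $\epsilon$ times a positive definite $I$-invariant form to $h_t$, and change $B_t$ accordingly. For small $\epsilon$, the form $\cI_\gamma$ stays negative definite on the given space. The change of phase under $\dot u=B_tu$ is continuous in $\epsilon$, so the bound passes to the limit.

Consider the operator $\mathcal D=B^{-1}d/dt$ on $L^2([0,T],h)$, with boundary conditions $u(0),u(T)\in\Lambda$. We have
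\[
\langle\mathcal Du,v\rangle=-\int_0^T\sigma(\dot u,v)\,dt,
\]
and $\mathcal D$ is self-adjoint with compact resolvent. It anticommutes with $I$, which preserves its domain. So its spectrum is symmetric about $0$.

The condition $u_a(T)\in\Lambda$ has codimension at most $2n$. When it holds, $\mathcal Du_a=a$. Hence $\|\mathcal Du\|<\|u\|$ for all nonzero $u$ in a space of dimension at least $l-2n$. It follows that $\mathcal D$ has at least $l-2n$ eigenvalues in $(-1,1)$, counted with multiplicity.

Let $\Psi^s_t$ be the fundamental solution of $\dot u=sB_tu$. The multiplicity of the eigenvalue $s$ is $\dim(\Psi^s_T\Lambda\cap\Lambda)$. For $u(t)=\Psi^s_tu_0$, we have
\[
\frac{d}{dt}\sigma(u,\partial_su)=h(u,u).
\]
So the path $(\Psi^s_T\Lambda)_{0\le s\le1}$ has positive definite crossing forms with $\Lambda$. Its Maslov index counts the eigenvalues in $[0,1]$, with weight $1/2$ at the endpoints. By symmetry of the spectrum, this is at least $(l-2n)/2$.

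This path is homotopic, with fixed endpoints, to $(\Psi^1_t\Lambda)_{0\le t\le T}$. By \eqref{eq:maslov}, we get $\Theta_T(\Lambda)\ge l/2-3n$. Passing from $\Lambda$ to $\ell$ costs at most $2n$.
\end{proof}

\section{Wrapping on symplectic resolutions}\label{sec:myers}
In this section, $\phi_t$ is the flow of $V$ and $h=h_H$. We prove the following theorem, which implies Theorem~\ref{thm:A} by Lemma~\ref{lem:finite}.

\begin{theorem}\label{thm:myers}
The Liouville domain $\{H\le1\}\subset X$ has linear index growth.
\end{theorem}

\subsection{Projection to a leaf}
Let $\fL$ be a symplectic leaf of $X^\aff\setminus\{o\}$. By Lemma~\ref{lem:psh}, the function $\rho^d$ is strictly plurisubharmonic on $\fL$. We denote the associated objects on $\fL$ by $V_\fL$, $h_\fL$, $B_\fL$ and $\nabla^\fL$.

\begin{lemma}\label{lem:lift}
Let $\gamma$ be a trajectory of $V$ with $\pi\gamma(0)\in\fL$. Then $\pi\gamma$ is a trajectory of $V_\fL$. There is a linear lifting $a\mapsto\widetilde a$, from sections of $T\fL$ along $\pi\gamma$ to vector fields along $\gamma$, such that $\cI_\gamma(\widetilde a)=\cI_{\pi\gamma}(a)$.
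\end{lemma}
\begin{proof}
Both $\pi$ and the inclusion of $\fL$ are Poisson maps. So, at a point over $\fL$, every real covector $\xi$ on $\bC^e$ satisfies
\begin{equation}\label{eq:poisson}
d\pi\bigl((\pi^*\xi)^\sharp\bigr)=(\xi|_\fL)^\sharp\in T\fL.
\end{equation}
Extend the brackets of the coordinate functions to polynomials on $\bC^e$. Contracting the resulting bivector with $d(\rho^d)$ gives a smooth vector field $\overline V$ on $\bC^e\setminus0$. It is $\pi$-related to $V$, and restricts on each leaf to the Hamiltonian field of that leaf. Hence the set of times that $\pi\gamma$ spends in any one leaf is open. By connectedness, $\pi\gamma$ stays in $\fL$.

Let $U_t\subset T_{\gamma(t)}X$ be the space of all vectors $(\pi^*\xi)^\sharp$. It is the $\sigma$-orthogonal complement of $\ker d\pi$. The linearized flow preserves $\ker d\pi$, because $V$ and $\overline V$ are $\pi$-related. So the $U_t$ form a subbundle $U$ along $\gamma$, preserved by the linearized flow. By \eqref{eq:poisson}, $d\pi$ maps $U$ onto $T\fL$.

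The form $h$ is pulled back from $\bC^e$. So $B$ takes values in $U$, and $\nabla$ preserves $U$. Using \eqref{eq:poisson} again, for a section $u$ of $U$ we have
\[
h(u,u)=h_\fL(d\pi\,u,d\pi\,u),\qquad d\pi(Bu)=B_\fL(d\pi\,u),\qquad d\pi(\nabla u)=\nabla^\fL(d\pi\,u).
\]
Define $\widetilde a$ using any smooth splitting of $U\to T\fL$. Then $u_{\widetilde a}$ is a section of $U$ which projects to $u_a$. The equality of the two forms follows.
\end{proof}

\subsection{Test fields}
\begin{proposition}\label{prop:leaf}
Let $\gamma$ be a trajectory in $\Sigma$ such that $\pi\gamma$ stays in a compact subset of one leaf $\fL$. Then $\Theta_T(\ell)\to\infty$ as $T\to\infty$, for every Lagrangian plane $\ell$ at $\gamma(0)$.
\end{proposition}
\begin{proof}
We compute on $\fL$ and omit the subscripts. Here $B$ is invertible. Put $Y=B^{-1}Z$. By compactness, there is $R$ with $h(Y,Y)\le R$ along $\pi\gamma$.

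Lemma~\ref{lem:euler} gives $h(Z,-)=\frac12dH$. By the definition of $B$, we have $h(Y,-)=-\sigma(Z,-)$. Since $H=1$, it follows that
\[
BZ=\tfrac12V,\quad h(Z,Z)=\tfrac12,\quad h(Z,V)=0,\quad h(Y,Z)=0,\quad h(Y,V)=-1.
\]
For real functions $f,g$ of $t$ vanishing near $0$, put
\[
u=fV+gZ,\qquad a=u+2f'Z+g'Y.
\]
Both $V$ and $Z$ are invariant under the linearized flow. So $\nabla u=f'V+g'Z+Bu=Ba$, that is, $u=u_a$. Expanding gives
\begin{equation}\label{eq:test}
h(a,a)-h(u,u)=2(f'g-fg')+2(f')^2+h(Y,Y)(g')^2.
\end{equation}

Choose $f_0,g_0\in C_c^\infty((0,1))$ with $\int(f_0'g_0-f_0g_0')=-1$. For an integer $j\ge0$, take $f(t)=f_0(t/\tau-j)$ and $g(t)=g_0(t/\tau-j)$. The integral of \eqref{eq:test} is at most
\[
-2+\frac1\tau\int_0^1\bigl(2(f_0')^2+R(g_0')^2\bigr).
\]
Fix $\tau$ so large that this is negative. The fields for different $j$ have disjoint supports. So on $[0,T]$, the form $\cI_{\pi\gamma}$ is negative definite on a space of dimension $\lfloor T/\tau\rfloor$. Now apply Lemma~\ref{lem:lift} and Proposition~\ref{prop:index}.
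\end{proof}

\subsection{Uniform growth}
The constant $R$ above may be unbounded near the boundary of a leaf. A compactness argument makes it unnecessary to estimate it there.

\begin{proof}[Proof of Theorem~\ref{thm:myers}]
Let $\mathcal G$ be the compact space of Lagrangian planes of $X$ at points of $\Sigma$. Proposition~\ref{prop:index} with $l=0$ gives
\begin{equation}\label{eq:lower}
\Theta_t(\ell)\ge-5n\qquad(\ell\in\mathcal G,\ t\ge0).
\end{equation}

We claim that for every $\ell\in\mathcal G$ there is $t>0$ with $\Theta_t(\ell)>1$. Suppose that this fails for some $\ell$. By \eqref{eq:cocycle} and \eqref{eq:lower}, we have $\Theta_s(D\phi_t\ell)\le1+5n$ for all $s,t\ge0$. By continuity, $\Theta_s\le1+5n$ on the forward limit set of $\ell$.

Let $\Gamma\subset\Sigma$ be the image of this limit set. It is nonempty, compact and invariant. Choose a leaf $\fL$ of least dimension among those meeting $\pi(\Gamma)$. Its boundary does not meet $\pi(\Gamma)$, so $\pi(\Gamma)\cap\fL$ is compact. By Lemma~\ref{lem:lift}, Proposition~\ref{prop:leaf} applies to every point of $\Gamma$ over $\fL$. This contradicts the bound on $\Theta_s$ and proves the claim.

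By compactness, there are times $t_1,\dots,t_m>0$ such that every $\ell\in\mathcal G$ satisfies $\Theta_{t_i}(\ell)>1$ for some $i$. Put $t_*=\max_it_i$. Any orbit segment of length $T$ splits into at least $T/t_*-1$ such steps and a remainder. By \eqref{eq:cocycle} and \eqref{eq:lower},
\[
\Theta_T(\ell)\ge T/t_*-1-5n.\qedhere
\]
\end{proof}

\section{Closed orbits}\label{sec:synge}
In this section, we prove Theorem~\ref{thm:B}. Here we cannot allow a bounded error in the index.

\subsection{A degree bound}
\begin{lemma}\label{lem:cz}
On a holomorphic symplectic manifold of complex dimension $2n$, let $x$ be a nondegenerate $1$-periodic orbit of a time-dependent Hamiltonian which is plurisubharmonic near $x$. Then $\deg x\le2n$ for the canonical phase.
\end{lemma}
\begin{proof}
Choose a complex symplectic trivialization of the tangent bundle along $x$. It is compatible with the canonical phase. So $\deg x=2n-\mu_{CZ}(\Phi^+)$, where $\Phi^+$ is the linearized flow. By Lemma~\ref{lem:connection}, $\Phi^+$ is generated by $Q_t+B_t$, with $Q_t$ complex linear.

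Let $\Phi^-$ be generated by $Q_t-B_t$. Then $\Phi^-=I\Phi^+I^{-1}$. Since $I$ reverses the sign of $\sigma$, the path $\Phi^-$ is nondegenerate and $\mu_{CZ}(\Phi^-)=-\mu_{CZ}(\Phi^+)$. The Conley--Zehnder index is monotone in the generating quadratic form, and $h\ge0$. So $\mu_{CZ}(\Phi^+)\ge\mu_{CZ}(\Phi^-)$, which gives $\mu_{CZ}(\Phi^+)\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $\epsilon>0$ be less than every period of the Reeb flow on $\Sigma$, and let $T>\epsilon$ not be a period.

\medskip\noindent\emph{Step 1: two Hamiltonians.}
Choose a smooth convex function $\kappa_+$ on $[0,\infty)$ which vanishes near $0$ and has slope $T$ on $[1,\infty)$. Choose a smooth function $\kappa_-\le\kappa_+$ and a number $R>2$ such that:
\begin{itemize}
\item $\kappa_-=\kappa_+$ on $[0,2]$;
\item $s\kappa_-'(s)$ is nondecreasing;
\item $\kappa_-'=\epsilon$ on $[R,\infty)$.
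\end{itemize}
For this, keep $s\kappa_-'(s)$ almost constant after $s=2$, until it meets the line $\epsilon s$.

The second condition says that $\kappa_-$ is a convex nondecreasing function of $\log s$. By Lemma~\ref{lem:psh}, the smooth function $\beta=\kappa_-(\rho^d)$ is plurisubharmonic on $\bC^e$. Put $K_\pm=\kappa_\pm(H)$. Thus $K_-=\beta\circ\pi$ is plurisubharmonic, although its slope returns to $\epsilon$.

\medskip\noindent\emph{Step 2: a perturbation.}
The variety $X$ may contain compact curves, so we change its complex structure before perturbing. Let $\Omega=\{H\le R+2\}$. For $\zeta\in\sqrt{-1}\,\bR$, the form $\re\omega_\zeta$ in Theorem~\ref{thm:twistor} is exact. For small such $\zeta$, Moser's argument gives a smooth family of embeddings $\iota_\zeta\colon\Omega\to X_\zeta$ with $\iota_\zeta^*\re\omega_\zeta=\sigma$, where $\iota_0$ is the inclusion.

Let $I_\zeta$ be the induced complex structure on $\Omega$. Extending the coordinates of $\pi$ to $\mathcal X$ gives $I_\zeta$-holomorphic maps $\pi_\zeta\colon\Omega\to\bC^e$, which converge to $\pi$ in $C^\infty$. For $\zeta\ne0$ the variety $X_\zeta$ is affine, so $\Omega$ has a strictly $I_\zeta$-plurisubharmonic function. Adding a small multiple of it to $\beta\circ\pi_\zeta$ gives a strictly $I_\zeta$-plurisubharmonic function arbitrarily close to $K_-$.

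Cut off its difference from $K_-$ outside $\{H\le R+1\}$, and add a still smaller generic time-dependent term. We obtain a $C^2$-small function $\delta_t$, supported in $\Omega$, such that:
\begin{itemize}
\item all $1$-periodic orbits of $K_\pm+\delta_t$ are nondegenerate;
\item $K_-+\delta_t$ is $I_\zeta$-plurisubharmonic on $\{H\le R+1\}$.
\end{itemize}
The Hamiltonian $K_+$ has no $1$-periodic orbits in $\{H\ge1\}$, and $K_-$ has none in $\{H\ge R\}$. So, for $\delta_t$ small enough, the orbits of $K_++\delta_t$ lie in $\{H<2\}$, and those of $K_-+\delta_t$ lie in $\{H<R+1\}$.

Since $H^1(\Omega;\bZ)=0$, the canonical phases for $I$ and $I_\zeta$ define the same degrees. By Lemma~\ref{lem:cz}, the complex $CF^*(K_-+\delta_t)$ vanishes in degrees above $2n$.

\medskip\noindent\emph{Step 3: continuation.}
Consider the continuation map
\[
CF^*(K_-+\delta_t)\longrightarrow CF^*(K_++\delta_t)
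\]
for a monotone homotopy which is constant on $\{H\le2\}$. Each generator $x$ of the target is also a generator of the source, with the same action. A solution between orbits of equal action has zero energy, so it is stationary, and stationary solutions are regular. Hence the map, restricted to these generators, is triangular with respect to the action, with diagonal entries $\pm1$. In particular, it is surjective on cochains.

So the target also vanishes above degree $2n$. Every cochain of degree $2n$ in the source is closed, so the map is surjective on $H^{2n}$. The source has slope $\epsilon$ at infinity and computes $H^*(X)$. Taking the colimit over $T$ proves the theorem.\qed

\section{Koszul duality}\label{sec:koszul}
\subsection{Preliminaries on microsheaves}\label{sec:prelim}
We use the sheaf of categories $\msh$ of \cite{NS}, over a field $k$, with no finiteness condition on microstalks. It depends on a Maslov datum, and a holomorphic symplectic manifold has a canonical one \cite[Theorem 1.1]{CKNS}. We allow this datum to be twisted by $w_2(N)$, where $N$ is any oriented real vector bundle on $X$, possibly zero.

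We say that $X$ is \emph{stably polarized} if $N\otimes\bC$ is stably isomorphic to the symplectic bundle $(TX,\sigma)$. Our datum is then the one induced by this polarization, and Floer theory is taken with background class $w_2(N)$.

Let $m_i$ be the microstalk at $x_i$, with its degree normalized by the canonical phase \cite[Corollary 1.3]{CKNS}. The $m_i$ preserve limits and colimits, and are jointly conservative. So they are corepresented by compact generators $P_i$ \cite{Nad,GPS3}. The functor $\Hom(P,-)$ identifies $\msh_C(X)$ with the category of right $A$-modules.

A microsheaf $F$ is \emph{perverse} if all $m_i(F)$ lie in degree $0$. It has \emph{finite rank} if they have finite-dimensional total cohomology. The \emph{characteristic cycle} of a perverse $F$ of finite rank is $\sum_i\dim m_i(F)\,[C_i]$.

We recall three results.

\begin{theorem}[Stabilization \cite{NS}]\label{thm:stab}
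Let $p\colon X'\to X$ be a smooth fibre bundle. Give a neighbourhood of the zero section of its fibrewise cotangent bundle the induced exact symplectic structure and the pulled-back Maslov datum. Then $\msh_{p^{-1}(C)}$ is the pull-back of $\msh_C$ as a sheaf of categories, compatibly with microstalks.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.5]{CKNS}}]\label{thm:ckns}
Consider the microsheaves with complex analytic Lagrangian support on the complex symplectization of a complex contact manifold. Those with microstalks in degrees $\le0$, and those with microstalks in degrees $\ge0$, form a t-structure. This holds over every open subset of the contact manifold.
\end{theorem}

Since this statement is local on the contact manifold, it remains true after twisting by a gerbe pulled back from that manifold.

\begin{theorem}[{\cite[Theorem 1.4]{GPS3}, \cite{GPS2}}]\label{thm:gps}
Let $W$ be a stably polarized real analytic Liouville manifold with subanalytic isotropic core, which is Weinstein up to deformation. Then $\Perf\cW(W)^\op$ is equivalent to the category of compact microsheaves on the core. A Lagrangian disk meeting the core only once, transversally at a smooth Lagrangian point, corresponds to a corepresentative of the microstalk there.
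\end{theorem}

\subsection{Microlocal skyscraper sheaves}
\begin{lemma}\label{lem:connective}
We have $H^j(A)=0$ for $j>0$.
\end{lemma}
\begin{proof}
For $d=1$ and the canonical datum, this follows directly from \cite[Theorem 1.6]{CKNS}. In general we use the contactization. Put $\lambda_\bC=\omega(Z,-)$. The symplectization of $(X\times\bC,\lambda_\bC+dz)$ is $X\times\bC\times\bC^*$, with the form $t(\lambda_\bC+dz)$. Let $\widetilde{\mathcal C}$ be its category of microsheaves supported on $C\times0\times\bC^*$.

The truncation functors of Theorem~\ref{thm:ckns} commute with microstalks, so they preserve $\widetilde{\mathcal C}$. The corepresentative $\widetilde P_i$ of the microstalk at $(x_i,0,1)$ is left orthogonal to $\widetilde{\mathcal C}^{\ge1}$. It therefore lies in $\widetilde{\mathcal C}^{\le0}$. So its microstalks $\Hom(\widetilde P_j,\widetilde P_i)$ lie in degrees $\le0$.

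Pass to the covering $t=e^s$, and use the coordinate $x'=e^{s/d}\cdot x$ on $X$. Since $\lambda_\bC(Z)=0$, the form becomes
\[
\lambda_\bC(x')+e^sdz=\lambda_\bC(x')-(e^sz)\,ds+d(e^sz).
\]
The last term is the differential of a function vanishing on the support, and is absorbed in the contactization. So the covering is the stabilization $X\times T^*\bC$, with support $C\times\bC$. By Theorem~\ref{thm:stab}, its category of microsheaves is $\msh_C(X)$. The canonical normalizations of the microstalks agree up to a shift independent of $i$.

Thus $\widetilde{\mathcal C}$ is the category of equivariant objects for an action of $\bZ$ on $\msh_C(X)$, generated by an autoequivalence $\tau$. The left adjoint of the forgetful functor sends $P_i$ to $\widetilde P_i$, whose underlying object is $\bigoplus_{l\in\bZ}\tau^lP_i$. So $\Hom(P_j,P_i)$ is a direct summand of $\Hom(\widetilde P_j,\widetilde P_i)$.
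\end{proof}

\begin{proposition}\label{prop:finitetype}
Every $H^j(A)$ is finite-dimensional.
\end{proposition}
\begin{proof}
Suppose that $X$ is stably polarized. Then Theorem~\ref{thm:gps} gives $A^\op\simeq\End_{\cW(X)}(\bigoplus D_i)$ for suitable gradings of the cocores, and Theorem~\ref{thm:A} applies. The general case is proved in the Appendix.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
By Lemma~\ref{lem:connective}, the category of $A$-modules has its standard t-structure. The heart consists of the perverse microsheaves, and is the category of $H^0(A)$-modules. With Proposition~\ref{prop:finitetype}, this proves (1).

A compact module $F$ has cohomology which is bounded above and finite-dimensional in each degree. So each truncation $\tau^{\ge-l}F$ has finite rank, and $F\simeq\lim_l\tau^{\ge-l}F$. This proves (3).

Part (2) now follows by a standard double centralizer argument; compare \cite[\S10]{Kel1}. The equivalence with $A$-modules gives $E\simeq\End_A(M)$. For a right $A$-module $F$, put
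\[
F^!=\Hom_A(F,M),\qquad F^{!!}=\Hom_E(F^!,M).
\]
The natural map $F\to F^{!!}$ is a quasi-isomorphism for $F=M$, and hence on the thick subcategory generated by $M$. Every simple $H^0(A)$-module is a summand of $M$. So this subcategory contains every module with finite-dimensional total cohomology, and in particular $A_l=\tau^{\ge-l}A$.

The complex $\Hom_A(\tau^{<-l}A,M)$ lies in degrees greater than $l$. So $A^!\simeq\operatorname{colim}_lA_l^!$. It follows that
\[
\End_E(M)=A^{!!}\simeq\lim_lA_l^{!!}\simeq\lim_lA_l\simeq A,
\]
compatibly with the natural map from $A$. This proves (2).\qed

\subsection{Proof of Theorem~\ref{thm:D}}
For a Weinstein manifold, the open--closed and closed--open maps are isomorphisms \cite{Gan,CDGG}. In our case they give
\[
HH_0(A)\cong SH^{2n}(X;k),\qquad SH^*(X;k)\cong HH^*(A).
\]
The first sends the identity $e_i$ of $P_i$, up to sign, to the image of the Poincar\'e dual of $D_i$ under $H^{2n}(X)\to SH^{2n}(X)$; see \cite{Laz}.

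(1) Keller \cite{Kel2} shows that two dgas have isomorphic Hochschild cohomology if there is a bimodule for which each is the derived centralizer of the other. Apply this to $M$, using Theorem~\ref{thm:C}(2).

(2) Put $A_0=H^0(A)$. By Lemma~\ref{lem:connective}, we have $HH_0(A)=A_0/[A_0,A_0]$. By Theorem~\ref{thm:B}, this space is spanned by $e_1,\dots,e_r$.

Since $k$ is algebraically closed, the characters of the simple $A_0$-modules are linearly independent functionals on this space. The character of $S_a$ takes the value $\dim m_i(S_a)\in k$ on $e_i$. So the characteristic cycles are linearly independent over $k$.

Each $e_i$ is a sum of primitive idempotents, and there is one conjugacy class of primitive idempotents for each simple module. So $\dim HH_0(A)$ is at most the number of simple modules. Independence of the characters gives equality.

Suppose that $\Ext^1(S_a,S_a)\ne0$. Then the quiver of $A_0$ has a loop, so $A_0$ surjects onto a matrix algebra over $k[x]/(x^2)$. The coefficient of $x$ in the trace is a nonzero functional on $A_0/[A_0,A_0]$. It vanishes on all idempotents, which is a contradiction.

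(3) Each $C_i$ is a closed exact graded Lagrangian. By Lemma~\ref{lem:cocore}, $HW^*(D_j,C_i)$ is one-dimensional for $i=j$ and zero otherwise. So, after shifts, the $C_i$ define $r$ distinct one-dimensional modules over $A^\op\simeq\End(\bigoplus D_j)$. By (2), there are at most $r$ simple modules. Hence these are all of them.

The argument for Theorem~\ref{thm:C}(2), applied to $A^\op$, now gives the duality. A closed exact brane defines a module with finite-dimensional total cohomology. By truncation, such a module is an iterated cone of shifts of simple modules.\qed

\subsection{Examples}
\begin{example}\label{ex:pol}
A stable polarization exists whenever $[TX]=[U]+[U^*]$ in topological K-theory for a virtual complex bundle $U$. For a smooth Hamiltonian reduction of $T^*R$ by a reductive group acting freely on the stable locus, take the class induced by the representation $R$ minus the adjoint representation. This covers smooth Nakajima quiver varieties and hypertoric varieties. A Slodowy variety has trivial normal bundle in the cotangent bundle of a flag variety, so it is also stably polarized.
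\end{example}

\begin{example}
For an ADE surface, the core is a union of spheres. Theorem~\ref{thm:D}(3) gives the core--cocore duality of \cite{EtL,LU,KS}, without the Adams grading, in every characteristic. The proof does not compute either algebra.
\end{example}

\begin{example}
The birationality of $\pi$ cannot be dropped. The cotangent bundle of an elliptic curve is projective over $\bC$, and satisfies all our other hypotheses. Here $A\simeq k[x^{\pm1},y^{\pm1}]$, and the Koszul dual of the core is only a completion of $A$. The proof fails at Proposition~\ref{prop:leaf}: the symplectic leaves of $\bC$ are points, and $Z$ is not tangent to them.
\end{example}

\section{Appendix: Proof of Proposition~\ref{prop:finitetype}}
We now drop the polarization hypothesis. As in the construction of microsheaves in \cite{NS}, we pass to a fibre bundle over $X$ on which a polarization exists. We show that linear index growth survives this step.

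\subsection{A framed Liouville domain}
Let $G=Sp(n)\times SU(\operatorname{rk}N)$. Let $p\colon X'\to X$ be the principal $G$-bundle of quaternionic unitary frames of $TX$ and special unitary frames of $N\otimes\bC$. Choose the bundle and a connection $\theta$ on it to be real analytic. On $X'\times\mathfrak g^*$, with coordinate $\xi\in\mathfrak g^*$, put
\[
\widehat\lambda=p^*\lambda+\langle\xi,\theta\rangle.
\]
Fix an invariant norm on $\mathfrak g^*$. Let $K=\kappa(H)$, where $\kappa$ is smooth and convex, vanishes near $0$, and satisfies $\kappa(1)=1$.

For small $\epsilon_0$, the form $d\widehat\lambda$ is symplectic on the compact set
\[
\Omega=\{K\le1,\ |\xi|\le\epsilon_0\}.
\]
The group $G$ preserves $\widehat\lambda$ and has moment map $\xi$. So the Liouville field satisfies $\widehat Z\xi=\xi$. Along $\xi=0$, it is the horizontal lift of $Z$. Put
\[
F=K+\epsilon^{-2}|\xi|^2,\qquad \widehat X=\{F\le1\}.
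\]
Since $ZK\ge K$, we have $\widehat ZF\ge F-O(\epsilon)$ on $\widehat X$. So, for small $\epsilon$, this is a Liouville domain with core $p^{-1}(C)\times0$.

Its completion is real analytic, and its core is subanalytic and isotropic. The field $\widehat Z$ is gradient-like for the Morse--Bott function $\psi+R|\xi|^2$ when $R$ is large. So $\widehat X$ is Weinstein up to deformation.

Both $T\widehat X$ and $p^*N\otimes\bC$ are trivialized, so $p^*N$ is a stable polarization. The canonical Maslov datum of $X$ is induced from $BSp$ \cite[\S3]{CKNS}, and $X'$ trivializes the classifying map. Hence the datum of this polarization is the pull-back of our datum on $X$.

\subsection{Index growth on the bundle}
\begin{lemma}\label{lem:bundle}
For small $\epsilon$, the domain $\widehat X$ has linear index growth.
\end{lemma}
\begin{proof}
The fibres of $\Omega\to X$ are disk bundles in $T^*G$. Split $T\Omega$ into the vertical bundle and its symplectic complement. Use the sum of two phases. On the vertical bundle, take the standard phase of $T^*G$. On the complement, take a $G$-invariant extension of the canonical phase of $X$.

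The functions $K$ and $|\xi|^2$ Poisson commute, and their flows preserve $\Omega$. Denote the changes of phase under these flows by $\Theta'$ and $\Theta''$. We claim that, after decreasing $\epsilon_0$, there are $c,c'>0$ such that, for $t\ge0$:
\begin{enumerate}
\item[(a)] $\Theta'_t\ge-c't$ on $\Omega$;
\item[(b)] $\Theta'_t\ge ct-c'$ on $\Omega\cap\{K\ge1/2\}$;
\item[(c)] $\Theta''_t\ge c|\xi|t-c'$ on $\Omega$.
\end{enumerate}

Statement (a) follows from compactness.

For (b), first take $\xi=0$. There the linearized flow preserves the coisotropic subbundle $\ker d\xi$, and induces the linearized flow of $K$ on its reduction $TX$. Test the phase on preimages of Lagrangian planes of $X$. By Theorem~\ref{thm:myers}, there is $t_0$ such that $\Theta'_{t_0}>2$ for all planes over $\{\xi=0,\ 1/2\le K\le1\}$. By continuity, $\Theta'_{t_0}>1$ over the invariant set $\Omega\cap\{K\ge1/2\}$ if $\epsilon_0$ is small. Now iterate, using \eqref{eq:cocycle}.

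For (c), note that the flow of $|\xi|^2$ covers the identity of $X$ and moves points along $G$-orbits. So the horizontal phase is constant. On the fibres, it is the geodesic flow of a bi-invariant metric on $G$, with speed $2|\xi|$. Up to a bounded error, the vertical change of phase is the Morse index of the geodesic. Since $G$ has positive Ricci curvature, this grows at least linearly in the length.

The flow of $F$ is the composite of the two commuting flows, so
\[
\Theta_t(\ell)=\Theta'_t(\ell)+\Theta''_{t/\epsilon^2}(\ell'),
\]
where $\ell'$ is the image of $\ell$ under the time $t$ flow of $K$. Consider a point with $F=1$. If $K\ge1/2$, then (b) and (c) give $\Theta_t\ge ct-2c'$. Otherwise $|\xi|\ge\epsilon/2$, and (a) and (c) give
\[
\Theta_t\ge\Bigl(\frac{c}{2\epsilon}-c'\Bigr)t-c'.
\]
The constants do not depend on $\epsilon$, so the slope is positive for small $\epsilon$.
\end{proof}

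\subsection{Descent}
Let $\widehat P_i$ corepresent the microstalk at a point of $p^{-1}(C)$ above $x_i$. By Lemmas~\ref{lem:bundle} and~\ref{lem:finite}, morphism complexes in $\Perf\cW(\widehat X)$ have finite-dimensional cohomology in each degree. By Theorem~\ref{thm:gps}, the same holds for $\Hom(\widehat P_j,\widehat P_i)$.

By Theorem~\ref{thm:stab}, over a small open subset of $C$, a microsheaf on $p^{-1}(C)$ is a local system on $G$ with values in microsheaves on $C$. So $p^*$ has a left adjoint $p_\sharp$, given by taking homology along the fibres. Since $p^*$ preserves microstalks, $P_i\simeq p_\sharp\widehat P_i$.

Microstalks commute with colimits. Hence $\Hom(P_j,P_i)=m_j(p_\sharp\widehat P_i)$ is the complex of chains on $G$ with coefficients in a local system with stalk $\Hom(\widehat P_j,\widehat P_i)$. As $G$ is a finite cell complex, this is an iterated cone of finitely many shifts of the stalk. So its cohomology is finite-dimensional in each degree. This proves Proposition~\ref{prop:finitetype}.\qed

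\begin{thebibliography}{CKNS24}
\small
\bibitem[Abo10]{Abo} M.~Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).
\bibitem[AF59]{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).
\bibitem[BL21]{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. 223 (2021).
\bibitem[BLPW16]{BLPW} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions II}, Ast\'erisque 384 (2016).
\bibitem[BPW16]{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque 384 (2016).
\bibitem[CDGG]{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.
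\bibitem[CGH24]{CGH} L.~C\^ot\'e, B.~Gammage and J.~Hilburn, \emph{Hypertoric Fukaya categories and categories $\mathcal O$}, arXiv:2406.01379.
\bibitem[CKNS22]{CKNS} L.~C\^ot\'e, C.~Kuo, D.~Nadler and V.~Shende, \emph{Perverse microsheaves}, arXiv:2209.12998.
\bibitem[CKNS24]{CKNS2} L.~C\^ot\'e, C.~Kuo, D.~Nadler and V.~Shende, \emph{The microlocal Riemann--Hilbert correspondence for complex contact manifolds}, arXiv:2406.16222.
\bibitem[Eke90]{Eke} I.~Ekeland, \emph{Convexity methods in Hamiltonian mechanics}, Springer, 1990.
\bibitem[EkL23]{EkL} T.~Ekholm and Y.~Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).
\bibitem[EtL17]{EtL} T.~Etg\"u and Y.~Lekili, \emph{Koszul duality patterns in Floer theory}, Geom. Topol. 21 (2017).
\bibitem[ES10]{ES} P.~Etingof and T.~Schedler, \emph{Poisson traces and D-modules on Poisson varieties}, with an appendix by I.~Losev, Geom. Funct. Anal. 20 (2010).
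\bibitem[Gan13]{Gan} S.~Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.
\bibitem[GPS24a]{GPS2} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem[GPS24b]{GPS3} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).
\bibitem[Kal06]{Kal1} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[Kal08]{Kal2} D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).
\bibitem[Kel94]{Kel1} B.~Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 27 (1994).
\bibitem[Kel03]{Kel2} B.~Keller, \emph{Derived invariance of higher structures on the Hochschild complex}, preprint, 2003.
\bibitem[KS25]{KS} T.~Kuwagaki and T.~Saito, \emph{Hodge microsheaves on cotangent bundles and plumbings}, arXiv:2502.04148.
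\bibitem[Laz19]{Laz} O.~Lazarev, \emph{Geometric and algebraic presentations of Weinstein domains}, arXiv:1910.01101.
\bibitem[LU22]{LU} Y.~Lekili and K.~Ueda, \emph{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, J. Topol. 15 (2022).
\bibitem[Li19]{Li} Y.~Li, \emph{Koszul duality via suspending Lefschetz fibrations}, J. Topol. 12 (2019).
\bibitem[Nad16]{Nad} D.~Nadler, \emph{Wrapped microlocal sheaves on pairs of pants}, arXiv:1604.00114.
\bibitem[NS20]{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.
\bibitem[NS23]{NS2} D.~Nadler and V.~Shende, \emph{Invariance of microsheaves on stable Higgs bundles}, arXiv:2301.01342.
\bibitem[RS93]{RS} J.~Robbin and D.~Salamon, \emph{The Maslov index for paths}, Topology 32 (1993).
\bibitem[Tsu57]{Tsu} Y.~Tsukamoto, \emph{On K\"ahlerian manifolds with positive holomorphic sectional curvature}, Proc. Japan Acad. 33 (1957).
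\bibitem[\v Ziv22]{Ziv} F.~\v Zivanovi\'c, \emph{Exact Lagrangians from contracting $\bC^*$-actions}, arXiv:2206.06361.
\end{thebibliography}

\end{document}
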